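\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inter}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{scholium}[theorem]{Scholium}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{main}}

\begin{document}

\title{Exotic embeddings of $3$-manifolds in $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the analogue of the smooth Schoenflies conjecture fails for every closed $3$-manifold of first Betti number one that embeds in $S^4$. Each such manifold has infinitely many smooth embeddings which are topologically isotopic and have pairwise non-diffeomorphic complements. The same holds for $0$-surgery on any slice link, for the double of any compact $3$-manifold in $S^4$ with boundary and with nontrivial torsion-free fundamental group, and for any manifold with a Heegaard embedding one of whose sides is aspherical but not contractible. All of these follow from one condition on a covering space of one side of one embedding.
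\end{abstract}

\maketitle

\section{Introduction}

Manifolds and maps are smooth unless they are called topological. A closed connected $3$-manifold $M\subset S^4$ cuts $S^4$ into two compact pieces, its \emph{sides}. Two embeddings of $M$ form an \emph{exotic pair} if they are topologically ambient isotopic, yet no diffeomorphism of $S^4$ carries one image to the other. Given the topological Schoenflies theorem, the smooth Schoenflies conjecture says exactly that $S^3$ has no exotic pair. Agol and Freedman \cite{AF} introduced Heegaard embeddings as a tool for uniqueness questions of this kind, for $S^3$ and for other $M$. We prove that uniqueness fails for every $M$ in several large classes.

Call a compact connected oriented $4$-manifold \emph{thin} if it has a connected regular cover, with nontrivial torsion-free deck group, in whose interior every compact set has a neighborhood that embeds in a rational homology $4$-sphere.

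\begin{maintheorem}
Let $M\subset S^4$ be a closed connected $3$-manifold with a thin side. Then there are embeddings $e_0,e_1,e_2,\ldots:M\hookrightarrow S^4$, any two of which are topologically ambient isotopic, such that the complements $S^4\setminus e_i(M)$ are pairwise non-diffeomorphic.
\end{maintheorem}

\begin{cor}\label{cor}
A closed connected $3$-manifold $M$ has such a sequence of embeddings in each of the following cases.
\begin{enumerate}
\item $M$ embeds in $S^4$ and $b_1(M)=1$.
\item $M$ is $0$-surgery on a nonempty slice link.
\item $M$ is the double of a compact connected orientable $3$-manifold $N\subset S^4$, where $\partial N\neq\emptyset$ and $\pi_1N$ is nontrivial and torsion-free.
\item $M$ has a Heegaard embedding with a side that is aspherical and not contractible.
\item $M=M_1\sharp M_2$, where $M_1$ is as in one of the cases above and $M_2$ embeds in $S^4$.
\end{enumerate}
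\end{cor}

\noindent\emph{Remark.} The $e_i$ are obtained by first knotting the given embedding, so we do not claim that they are topologically isotopic to it. A thin side has infinite fundamental group. The theorem therefore says nothing about $S^3$: the Schoenflies conjecture remains open, as does the question in \cite{AF} of isotoping a $3$-sphere to have one local maximum.

\medskip
Embeddings distinguished by the fundamental groups of their sides are plentiful; see Hillman \cite{Hillman}, from whom we take the operation of knotting an embedding along a circle in one side. Exotic hypersurfaces have been found for specially constructed $3$-manifolds \cite{KMT, Fillings}, whereas here $M$ is given in advance. The closest work is that of Niu \cite{Niu}. He starts from a topologically trivial, smoothly knotted $2$-sphere announced by OpenAI, and deduces that there are exotic copies of the $2$-dimensional unlinks by lifting its exterior to covers of $\sharp_kS^1\times S^3$. A similar lifting argument appears in \cite{Verjovsky}. We do not use the announced results.

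Our smooth invariant is Miyazawa's real Seiberg--Witten degree \cite{Miyazawa}. His exotic projective planes come from a $2$-knot of degree $3$ whose group becomes cyclic when the meridian is given order two. We follow that idea with a $2$-knot for which order four suffices. Nothing needs to be known about the Floer homology of $M$. Instead, we bound the number of copies of this knot's exterior per unit length of an infinite cover of one side, and thinness makes everything that depends on $M$ drop out of the count.

Section 2 gives examples of thin sides. Section 3 constructs the $2$-knots we need and finds the effect of inserting them along circles, in both categories. Section 4 proves Theorem \ref{main}. Section 5 treats Heegaard embeddings and slice disks.

\section{Embeddings with a thin side}

Most of our examples rest on one observation.

\begin{lemma}\label{double}
A compact connected oriented $4$-manifold $V$ with $\partial V\ne\emptyset$ and $b_2(V)=b_3(V)=0$ embeds in a rational homology $4$-sphere.
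\end{lemma}

\begin{proof}
The double $DV$ retracts onto either half, so $H_k(DV)\cong H_k(V)\oplus H^{4-k}(V)$. Thus $b_2(DV)=0$ and either half carries $H_1(DV;\Q)$. Surger circles in the second half that represent a basis of $H_1(DV;\Q)$. The result has $b_1=0$ and Euler characteristic $2$, and it contains the first half.
\end{proof}

\begin{prop}\label{bone}
A side $A$ with $b_1(A)>0$ and $b_2(A)=0$ is thin.
\end{prop}

\begin{proof}
Choose an epimorphism $\pi_1A\to\Z$, and let $A_\infty$ and $A_p$ be the associated infinite and $p$-fold cyclic covers. Alexander duality gives $H_3(A)=0$. So $H_2(A;\Z/p)=H_3(A;\Z/p)=0$ for all large primes $p$. The regular representation of a cyclic group of order $p$ over $\Z/p$ has a filtration with trivial quotients. Hence the same vanishing holds for $A_p$, and Lemma \ref{double} applies to $A_p$. Finally, any relatively compact open subset of $A_\infty$ maps injectively to $A_p$ for large $p$.
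\end{proof}

If $A$ and $B$ are the sides of $M$, then $b_1(A)+b_1(B)=b_1(M)$ and $b_2(A)=b_1(B)$. So when $b_1(M)=1$, \emph{every} embedding of $M$ has a thin side. The proposition also applies to the exterior in $B^4\subset S^4$ of slice disks for a link, whose boundary is the $0$-surgery. This gives parts (1) and (2) of Corollary \ref{cor}. The next two propositions give parts (3) and (5).

\begin{prop}
If $N$ is as in Corollary \ref{cor}(3), its neighborhood $N\times I\subset S^4$ is thin.
\end{prop}

\begin{proof}
Use the universal cover. The double $DN$ retracts onto $N$, so $\widetilde N$ embeds in the universal cover of $DN$. By geometrization, the universal cover of a closed orientable $3$-manifold embeds in $S^3$ (see \cite{BN}). Hence $\widetilde N\times I$ embeds in $S^4$.
\end{proof}

This covers $S^1\times\Sigma_g$ for $g\geq1$. It also covers $N_0\sharp(-N_0)$ for every aspherical cyclic branched cover $N_0$ of a knot, since the punctured $N_0$ embeds in $S^4$ \cite{Zeeman}. Many of the latter manifolds are homology spheres.

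\begin{prop}
If $A$ is thin and $A'\subset S^4$ is a side of an embedded $3$-manifold, then $A\natural A'$ is thin.
\end{prop}

\begin{proof}
Embed $A\natural A'$ in $A$ by placing $A'$ in a ball in a collar of $\partial A$. This embedding is onto on $\pi_1$. Pull back the given cover of $A$.
\end{proof}

\section{Inserting $2$-knots along circles}

Let $V$ be a compact oriented $4$-manifold with boundary $S^1\times S^2$. To \emph{insert} $V$ along a circle in an oriented $4$-manifold is to replace a tubular neighborhood $S^1\times B^3$ of the circle by $V$. Call $V$ a \emph{homology circle} if $S^1\times\mathrm{pt}\to V$ is an isomorphism on integral homology. Inserting a homology circle does not change homology.

Every circle in $S^4$ has exterior $S^2\times D^2$. So if we insert the exterior of a $2$-knot along a circle in $S^4$, a suitable choice of gluing map returns $S^4$. We always make such a choice. If the circle misses $M\subset S^4$, we get a new embedding of $M$.

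Let $Y$ be the double cover of $S^3$ branched along the $(-2,3,7)$ pretzel knot. It is the Brieskorn homology sphere $\Sigma(2,3,7)$. Let $Q\subset S^3$ be the quaternion group of order $8$. The following construction is of the type studied by Litherland \cite{Litherland} and Plotnick \cite{Plotnick}.

\begin{prop}\label{knots}
There are oriented $3$-manifold bundles $X$ and $X'$ over the circle, with sections $\mu$ and $\mu'$, having the following properties.
\begin{enumerate}
\item $X$ is the mapping torus of the covering involution of $Y$.
\item The quotient of $\pi_1X$ by the normal closure of $\mu^4$ is $\Z/4$, generated by $\mu$.
\item $X'$ has fiber $Q\backslash S^3$. Its fundamental group is $\Pi=Q\rtimes\langle m\rangle$, where $m=[\mu']$ acts on $Q$ with order $3$.
\item The exteriors $E$ of $\mu$ and $E'$ of $\mu'$ are exteriors of $2$-knots in the standard $S^4$.
\end{enumerate}
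\end{prop}

\begin{proof}
Let $F$ be the double cover of a disk branched at three points, with covering involution $\tau$. The braid $\sigma_1\sigma_2^{-1}$ lifts to a diffeomorphism $h_0$ of $F$ that commutes with $\tau$ and is the identity on a collar of $\partial F$. The full twist $(\sigma_1\sigma_2)^3$ lifts to a diffeomorphism $H$ that equals $\tau$ off the collar, and rotates the circles of the collar through angles running from $\pi$ to $0$. These two maps commute. Put $h=h_0H^2$.

Write $Y(f)$ for the open book with page $F$ and monodromy $f$. Its fundamental group is $\pi_1F$ modulo the relations $f_*(g)=g$. If $f$ lifts a braid, $Y(f)$ is the double cover of $S^3$ branched along the closed braid. The maps $h$, $H$ and $h_0^2$ lift the braids
\[
\sigma_1\sigma_2^{-1}(\sigma_1\sigma_2)^6,\qquad(\sigma_1\sigma_2)^3,\qquad(\sigma_1\sigma_2^{-1})^2 .
\]
The first is conjugate to $(\sigma_1\sigma_2)^5\sigma_1^2$ and closes to the $(-2,3,7)$ pretzel knot. The others close to the $(3,3)$ torus link and the figure-eight knot. So
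\[
Y(h)=Y,\qquad Y(H)=Q\backslash S^3,\qquad Y(h_0^2)=L(5,2).
\]

Let $W$ be the $F$-bundle over $S^1\times S^1$ with monodromy $h$ along the first circle and $H$ along the second. Set
\[
X=W\cup(\partial F\times D^2\times S^1),\qquad X'=W\cup(\partial F\times S^1\times D^2),
\]
with $\mu=\mathrm{pt}\times0\times S^1$ and $\mu'=\mathrm{pt}\times S^1\times0$. Then $X'$ is a bundle with fiber $Y(H)$, and $X$ is the mapping torus of the map of $Y(h)$ induced by $H$. That map differs from the covering involution by a rotation in the $\partial F$ direction, supported near the binding, whose angle can be scaled to zero. This proves (1).

For (2), consider the image of $\pi_1F$ in the quotient. The automorphisms $\alpha$ of $\pi_1F$ such that $\alpha(g)$ and $g$ have the same image for all $g$ form a group. This group contains $h_*$. It contains $H_*^4$, because conjugation by $\mu$ induces $H_*^{\pm1}$. Hence it contains $(h_0^2)_*=h_*^2H_*^{-4}$. So the image of $\pi_1F$ is a quotient both of $\pi_1L(5,2)$ and of the perfect group $\pi_1Y$, and must be trivial. This proves (2).

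Divide $\partial F$ into two arcs $I_1$ and $I_2$. Surgery on $\mu$ with the product framing gives
\[
S=W\cup(I_1\times D^2\times S^1)\cup(I_2\times S^1\times D^2)\cup(\partial I_1\times D^2\times D^2).
\]
By symmetry, surgery on $\mu'$ gives the same manifold. So $E$ and $E'$ are exteriors of $2$-spheres in $S$. By (2), $S$ is simply connected. Since $\chi(S)=2$, it is a homotopy $4$-sphere. It follows that $m$ normally generates $\Pi$, so that $m$ acts on $Q/\{\pm1\}$ with order $3$. As $\operatorname{Aut}Q$ is the symmetric group on four letters, $m$ acts on $Q$ with order $3$. This proves (3).

It remains to recognize $S$. Every diffeomorphism of $Q\backslash S^3$ is isotopic to left multiplication by an element of the binary octahedral group \cite{McCullough}. So $X'=\Pi\backslash(S^3\times\R)$, where $m$ acts by $(x,r)\mapsto(vx,r+1)$ for some $v$ with $v^{24}=1$. Write $v=e^\xi$. The isometric flow $(x,r)\mapsto(xe^{s\xi},r+s)$ descends to a periodic flow on $X'$. The orbit of $(1,0)$ is a section homotopic, hence isotopic, to $\mu'$.

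A tubular neighborhood of this orbit can be identified with $S^1\times B^3$ so that the flow is a product of rotations. Changing the identification by a full turn about the axis of rotation in $B^3$ preserves this form and realizes the other framing. Thus the flow extends over the surgery with either framing, and $S$ has a nontrivial circle action. A homotopy $4$-sphere with a nontrivial circle action is diffeomorphic to $S^4$, by Fintushel \cite{Fintushel} and Pao \cite{Pao} together with the $3$-dimensional Poincar\'e conjecture.
\end{proof}

The manifold $E$ fibers over the circle with fiber a homology ball. So its infinite cyclic cover is acyclic, and $E$ and its finite cyclic covers are homology circles. Along a circle of order four, the insertion of $E$ is topologically invisible.

\begin{lemma}\label{top}
Let $N$ be a compact connected oriented $4$-manifold with finite fundamental group. Let $N'$ be obtained by inserting $E$ along a circle $\gamma$ of order $4$ in $\pi_1N$. Then the inclusions of the exterior of $\gamma$ identify $\pi_1N'$ with $\pi_1N$, the image of $\pi_1E$ is $\langle\gamma\rangle$, and $N'$ is homeomorphic to $N$ relative to the boundary.
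\end{lemma}

\begin{proof}
The statements about groups follow from van Kampen's theorem and Proposition \ref{knots}(2).

Every $2$-knot is concordant to the unknot \cite{Kervaire}. The exterior $U$ of a concordance is a homology cobordism, relative to the boundary, from $S^1\times B^3$ to $E$. By obstruction theory there is a degree one normal map $U\to S^1\times B^3\times I$ that is the identity over $S^1\times B^3\times0$ and over $S^1\times S^2\times I$. On $E$ it is a homology equivalence with $\Z[\Z]$ coefficients, and it is simple since $\operatorname{Wh}(\Z)=0$. It therefore has a surgery obstruction in $L_5^s(\Z[\Z])$ \cite{CS}.

Extend by the identity to a normal map over $N\times I$. This is a normal cobordism from the identity of $N$ to a simple homotopy equivalence $N'\to N$. Its surgery kernel is induced from that of $U$, so its obstruction is the image of the previous one under
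\[
L_5^s(\Z[\Z])\longrightarrow L_5^s(\Z[\Z/4])\longrightarrow L_5^s(\Z[\pi_1N]).
\]
The middle group is zero \cite{HT}. Hence surgery in dimension five gives an $s$-cobordism from $N$ to $N'$, relative to the boundary. Finite groups are good, so it is a topological product \cite[Theorem 7.1A]{FQ}.
\end{proof}

We turn to the invariant that sees the insertion smoothly.

\medskip
\noindent{\bf Definition.} A \emph{real manifold} is a connected oriented $4$-manifold $Z$ with an orientation-preserving involution $\iota$, whose fixed set is empty or a surface, together with a \emph{real structure}. This is a spin$^c$ structure with an antilinear lift $I$ of $\iota$ to the spinors, compatible with Clifford multiplication and satisfying $I^2=1$. A closed real manifold is \emph{admissible} if $b_2(Z)=0$ and $\iota$ acts trivially on $H^1(Z;\R)$.

\medskip
\noindent\emph{Note.} Suppose a spin manifold has a connected regular cover with deck group $\langle T\rangle\cong\Z/4$. Then the intermediate double cover is real. Its spinors are those $\psi$ on the $4$-fold cover with $T^2\psi=-\psi$, and $I=jT$, where $j$ is the quaternionic structure. In particular the connected double covers of $X$, $S^1\times S^2$ and $S^1\times B^3$ are real. In these three cases the real structure is unique up to isomorphism. Indeed, the condition $\iota^*c_1=-c_1$ determines the spin$^c$ structure. Two choices of $I$ differ by an $\iota$-invariant map $u$ to $U(1)$. The transfer on $H^1$ is onto, so $u=v\cdot\iota^*v$ for some gauge transformation $v$, which then conjugates one choice to the other.

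\medskip
Let $Z$ be admissible. Fix an invariant metric and an $I$-invariant spin$^c$ connection $\nabla$ with flat determinant. For imaginary $1$-forms $a$ with $\iota^*a=-a$ and positive spinors with $I\psi=\psi$, consider the real Seiberg--Witten map
\[
(a,\psi)\longmapsto\bigl(d^*a,\ d^+a-q(\psi),\ D_{\nabla+a}\psi\bigr).
\]
By admissibility, $d^*\oplus d^+$ is invertible on anti-invariant forms and the Dirac operator has index zero. The map is the sum of a Fredholm operator and a compact map, and preimages of bounded sets are bounded \cite{BF}. The absolute value of its degree does not depend on the metric, and we denote it by $\deg Z$. This is Miyazawa's invariant \cite{Miyazawa}. For free involutions the equations are those of Nakamura \cite{Nakamura}.

After a generic perturbation of the curvature equation, the degree is a signed count of solutions. Exactly one solution has $\psi=0$, and the others occur in pairs $(a,\pm\psi)$. So $\deg Z$ is odd. If $Z$ has an invariant metric of positive scalar curvature, then $\deg Z=1$ by the Weitzenb\"ock formula. We need one computation, a case of Miyazawa's formula for twist-roll spun knots.

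\begin{theorem}[Miyazawa \cite{Miyazawa}]\label{miy}
The double cover of $S^4$ branched along the $2$-twist spin of the $(-2,3,7)$ pretzel knot has degree $3$.
\end{theorem}

If $U$ is a compact real manifold with boundary $S^1\times S^2$, on which $\iota$ is the half turn of $S^1$, write $\widehat U=U\cup(S^1\times B^3)$. By the Note, this is a real manifold. The next lemma is the usual gluing theorem across necks of positive scalar curvature; compare \cite{Miyazawa, Nakamura}.

\begin{lemma}\label{glue}
\begin{enumerate}
\item Let $U$ and $V$ be real manifolds with boundary as above, and let $V$ be a homology circle. Then $U\cup V$ is admissible if and only if $\widehat U$ is, and in that case
\[
\deg(U\cup V)=\deg\widehat U\cdot\deg\widehat V .
\]
\item Let $Z$ be admissible and let $R$ be a rational homology $4$-sphere. Form $Z\sharp R\sharp R$ equivariantly at a free orbit, with conjugate spin$^c$ structures on the two copies of $R$. Then $\deg(Z\sharp R\sharp R)=\deg Z$.
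\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim follows from the Mayer--Vietoris sequence. Give $S^1\times S^2$ its product metric. Its scalar curvature is positive and its anti-invariant real cohomology vanishes. So the three-dimensional real equations have a single solution up to gauge. That solution is reducible and nondegenerate, with stabilizer $\{\pm1\}$. Up to gauge, every finite energy solution on the cylinder is constant.

Attach a cylindrical end to $U$. Let $\mathcal M(U)$ be the space of finite energy real solutions, modulo real gauge transformations that tend to $1$. It is compact, because there are no trajectories to break off. Its expected dimension is zero, because the index vanishes both on $\widehat U$ and on $S^1\times B^3$.

A generic compactly supported perturbation of the curvature equation makes $\mathcal M(U)$ regular. At irreducible solutions this is the usual argument, carried out near a free orbit. At the unique reducible solution we need the Dirac operator, of index zero, to be invertible. If it is not, take nonzero elements of its kernel and cokernel. By unique continuation they are both nonzero along some free orbit. Clifford multiplication by a suitable anti-invariant $1$-form supported near that orbit pairs them nontrivially, and adding a small multiple of this form to the connection reduces the kernel.

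Let $n(U)$ be the signed count of $\mathcal M(U)$, defined up to an overall sign. The zeros of the real Seiberg--Witten map on $U\cup V$ are the solutions modulo the identity component of the real gauge group; the other component is that of $-1$. For a long neck, the unobstructed gluing construction \cite{Froyshov}, performed with $I$-invariant data, identifies these zeros with $\mathcal M(U)\times\mathcal M(V)$. Signs multiply, up to an overall sign. Thus $\deg(U\cup V)=|n(U)n(V)|$. Taking $U=V=S^1\times B^3$ gives $|n(S^1\times B^3)|=1$, and the formula follows.

(2) Stretch the two $3$-sphere necks. A real configuration on the two copies of $R$ is an ordinary configuration on one copy. Since $b_1(R)=b_2(R)=0$, the irreducible solutions on $R$ have expected dimension $-1$ and the Dirac operator has index zero. So for a generic perturbation the only solution on $R$ is reducible, and it is regular. As in the blow-up formula, gluing then gives the same signed count for $R$ as for $S^4$.
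\end{proof}

\begin{lemma}\label{divide}
Let $Z$ be admissible, with $\iota$ free. Suppose $Z/\iota$ contains $k$ disjoint copies of $E$, with any orientations, over each of which the double cover is nontrivial. Then $3^k$ divides $\deg Z$.
\end{lemma}

\begin{proof}
Let $X_2$ be the connected double cover of $X$. By Zeeman's theorem \cite{Zeeman}, the exterior of the $2$-knot in Theorem \ref{miy} is the exterior of a section of $X$. Apply Lemma \ref{glue}(1), with $V$ the double cover of that exterior and $U=D^2\times S^2$. Here $\widehat U$ is the round $S^4$ with a rotation, so $\deg X_2=3$. This holds for both orientations: the monodromy of $X$ is an involution, so reflecting the base circle gives an orientation-reversing diffeomorphism of $X$.

Now take $V\subset Z$ to be the preimage of one copy of $E$. Then $\widehat V=X_2$, with its unique real structure. Replacing $V$ by $S^1\times B^3$ gives an admissible manifold of degree $(\deg Z)/3$. Induct on $k$.
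\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{theorem}\label{main}
Let $M\subset S^4$ be a closed connected $3$-manifold with a thin side. Then there are embeddings $e_0,e_1,e_2,\ldots:M\hookrightarrow S^4$, any two of which are topologically ambient isotopic, such that the complements $S^4\setminus e_i(M)$ are pairwise non-diffeomorphic.
\end{theorem}

\begin{proof}
Write $S^4=A\cup_MB$ with $A$ thin. Let $A^\Gamma\to A$ be a cover as in the definition, with deck group $\Gamma$. We modify $A$ by three rounds of insertions.

\begin{enumerate}
\item Insert $E$ along a circle in $A$ whose image in $\Gamma$ is nontrivial, and hence of infinite order. The new side has fundamental group $\pi_0=\pi_1A*_{\Z}\pi_1X$. Let $d$ be the number of elements in a finite generating set of $\pi_0$, and fix an integer $r>24d/7$.

\item The quotient of $\pi_1Y$ by its center is the $(2,3,7)$ triangle group. Choose $y\in\pi_1Y\subset\pi_1E$ whose image there has order $3$. In the copy of $E$ just inserted, take $r$ disjoint circles representing $y$, and insert $E'$ along each. Call the result $A_0$.

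\item The part of $E'$ lying over $[\frac14,\frac34]\subset\R/\Z$ is the product of a punctured $Q\backslash S^3$ with an interval. In this product take $n$ disjoint circles, all representing the same element of order $4$ in $Q$, and insert $E$ along each. Do this in all $r$ copies of $E'$. Call the result $A_n$.
\end{enumerate}

By Proposition \ref{knots}(4), each $A_n\cup B$ is orientation-preservingly diffeomorphic to $S^4$. This gives an embedding of $M$ for each $n\geq0$. By Lemma \ref{top}, applied repeatedly inside the products in step (3), $A_n$ is homeomorphic to $A_0$ relative to $M$. So any two of these embeddings differ by an orientation-preserving homeomorphism of $S^4$. Every such homeomorphism is topologically isotopic to the identity \cite{FQ}. It remains to tell the $A_n$ apart.

The group $\pi=\pi_1A_n$ does not depend on $n$. It is the fundamental group of a tree of groups with infinite cyclic edge groups. The vertex groups are $\pi_1A$, $\pi_1X$, and $r$ copies $\Pi_j=Q_j\rtimes\langle m_j\rangle$ of $\Pi$. Replacing $\pi_1A$ by its quotient $\Gamma$ gives another tree of groups, with fundamental group $G$, and an epimorphism
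\[
\rho:\pi\longrightarrow G .
\]
The groups $\Gamma$ and $\pi_1X$ are torsion-free. Hence every finite subgroup of $G$ is conjugate into some $Q_j$.

We have no control over the torsion in $\pi_1A$, and a diffeomorphism might move some $Q_j$ into it. This is the reason for using many copies of $E'$.

\begin{lemma}\label{rank}
Every epimorphism $\phi:\pi\to G$ is injective on at least one $Q_j$.
\end{lemma}

\begin{proof}
Suppose $\phi$ is not injective on $Q_j$. Then $Q_j\cap\ker\phi$ is nontrivial and normalized by $m_j$, so it is $\{\pm1\}$ or $Q_j$. The first case is impossible, because $G$ contains no $\Z/2\times\Z/2$. So if the lemma fails, $\phi$ kills every $Q_j$ and factors through $\pi_0$. Then $G$ is generated by $d$ elements.

Let $G_0$ be obtained from $\Gamma*_\Z\pi_1X$ by killing the center of $\pi_1Y$. It is still an amalgam over $\Z$. So it is infinite, and $y$ has order $3$ in it. The group $P=\Pi/\langle m^3\rangle$ has order $24$. Thus $G$ maps onto the amalgam of $G_0$ with $r$ copies of $P$ along $\Z/3$.

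We use two standard facts about the first $\ell^2$-Betti number (see \cite{Lueck}). It is at most the number of generators. For a finite group $C$,
\[
b_1^{(2)}(G'*_CG'')=b_1^{(2)}(G')+b_1^{(2)}(G'')+\frac1{|C|}-\frac1{|G'|}-\frac1{|G''|}.
\]
Together they give $d\geq r(\frac13-\frac1{24})=7r/24$, contrary to the choice of $r$.
\end{proof}

The heart of the proof is the following bound.

\begin{lemma}\label{bound}
There is a constant $c\geq1$, independent of $n$, with the following property. Let $C\subset G$ be cyclic of order $4$. Suppose $\inter A_n$ contains $s$ disjoint copies of $E$, for each of which $\rho(\pi_1E)$ is conjugate to $C$. Then $s\leq cn$.
\end{lemma}

\begin{proof}
We may assume that $C\subset Q_j$. Let $\overline A\to\inter A_n$ be the regular cover with deck group $G$. The copies of $S^1\times S^2$ created in steps (1) and (2) lift to copies of $\R\times S^2$, which we call \emph{walls}. The walls cut $\overline A$ into \emph{chambers}, and the dual graph is the Bass--Serre tree of $G$. Filling each wall of a chamber with $\R\times B^3$ gives one of three manifolds:
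\begin{itemize}
\item the interior of $A^\Gamma$;
\item the universal cover of $X$, which is $\R^4$;
\item $S^3\times\R$, with copies of the $4$-fold cyclic cover of $E$ inserted along circles that miss $S^3\times\Z$.
\end{itemize}
In each case, every compact set has a neighborhood that embeds in a rational homology sphere. For the first this is our hypothesis. For the third, cut along two distant integer levels and cap off with balls.

The group $C$ fixes one vertex of the tree. It fixes no edge, and neither does its subgroup of order two, because edge groups are torsion-free. So $\overline A/C$ is again a tree of chambers. They are all of the three types above, except for one, the \emph{core}. Put $L=C\backslash S^3$. The filled core is $L\times\R$ with insertions along circles. Each $L\times[i,i+1]$ double covers $X'$ cut along a fiber, so it contains at most $2n$ of these circles. They are of two kinds:
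\begin{enumerate}
\item[(a)] the circle generates $\pi_1L=C$, and $E$ is inserted along it;
\item[(b)] the circle has order $2$ in $C$, and the connected double cover of $E$ is inserted along it.
\end{enumerate}
The subgroup of order $2$ in $C$ defines a double cover of $\overline A/C$, which is trivial away from the core. The element $t=m_j^3$ commutes with $C$. It acts on $\overline A/C$ as a deck transformation of infinite order, preserving the core and shifting its $\R$ coordinate by $3$.

\medskip
\noindent\emph{Closing up the core.} For an interval $J$ with integer endpoints, let $W_J$ be the part of the filled core over $J$, with its two ends identified. This is $L\times S^1$ with at most $2n|J|$ insertions. Let $Z_J\to W_J$ be the double cover defined by $C\to\Z/2$.

Homotopy implies isotopy for circles in a $4$-manifold. So we may move each circle of kind (b) to a $2$-cable in its own tubular neighborhood $S^1\times B^3$ of a circle generating $C$. Regard that neighborhood, with the insertion made, as a single piece. Then $W_J$ is obtained from $L\times S^1$ by inserting at most $2n|J|$ pieces, all along circles generating $C$. These pieces come from a finite list that depends only on $E$, because $S^1\times S^2$ has finite mapping class group.

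Each piece is a homology circle, and so is its connected double cover $V$. By the Note in Section 3, $V$ has a real structure; fix one for each piece in the list. Let $c_0\geq1$ bound the exponent of $3$ in the finitely many odd integers $\deg\widehat V$. By the same Note, the double cover of $L\times S^1$ is real. It is admissible and has positive scalar curvature, so its degree is $1$. Lemma \ref{glue}(1) now makes $Z_J$ admissible, with
\begin{equation}\label{upper}
v_3(\deg Z_J)\leq2c_0n|J|,
\end{equation}
where $v_3$ denotes the exponent of $3$.

\medskip
\noindent\emph{Embedding the translates.} Each of the $s$ copies of $E$ has a homeomorphic lift to $\overline A/C$ whose fundamental group maps onto $C$. The double cover is nontrivial over such a lift. Let $D$ be the union of one such lift of each copy, and put
\[
D_k=D\cup tD\cup\dots\cup t^{k-1}D .
\]
This is a disjoint union of $sk$ copies of $E$. Its intersection with the closed core lies over the interior of an interval $J$ with integer endpoints and $|J|\leq3k+c_1$. The constant $c_1$ depends on $D$ but not on $k$.

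Choose a finite subtree of chambers that contains the core and every chamber meeting $D_k$. For each wall between two of these chambers, choose a compact interval $J'$ such that $D_k$ meets the wall inside $\inter J'\times S^2$. This determines a $4$-ball $J'\times B^3$ in each of the two adjacent filled chambers. The balls in the core can be taken to lie over $\inter J$.

In each filled chamber other than the core, these balls and the part of $D_k$ in that chamber form a compact set. Embed a neighborhood of it in a rational homology sphere $R_i$, oriented compatibly. For the core, use $W_J$. Now form the connected sum along the pairs of balls. On $J'\times S^2$ this is the same gluing as in $\overline A/C$. We obtain an embedding
\[
D_k\hookrightarrow W_J\sharp R_1\sharp\cdots\sharp R_l .
\]
The target has the double cover $Z=Z_J\sharp R_1\sharp R_1\sharp\cdots\sharp R_l\sharp R_l$. It restricts on $D_k$ to the given double cover, since the two agree on the core, both are trivial off it, and each $J'\times S^2$ is connected.

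By Lemma \ref{divide}, $3^{sk}$ divides $\deg Z$. By Lemma \ref{glue}(2), $\deg Z=\deg Z_J$. Comparing with \eqref{upper},
\[
sk\leq2c_0n(3k+c_1).
\]
Let $k\to\infty$ to get the lemma with $c=6c_0$.
\end{proof}

We can now finish. Let $f:\inter A_{n'}\to\inter A_n$ be a diffeomorphism, not necessarily orientation-preserving. By Lemma \ref{rank}, $\rho f_*$ is injective on some $Q_j$. Step (3) placed $n'$ disjoint copies of $E$ in the $j$th copy of $E'$. Up to conjugacy, their fundamental groups all map onto the same subgroup of order $4$ in $Q_j$. Lemma \ref{bound}, applied to their images under $f$, gives
\[
n'\leq cn .
\]
Put $n_0=0$ and $n_{i+1}=cn_i+1$, and let $e_i$ be the embedding with sides $A_{n_i}$ and $B$. The manifolds $\inter A_{n_i}$ are pairwise non-diffeomorphic. Hence so are the complements $S^4\setminus e_i(M)\cong\inter A_{n_i}\sqcup\inter B$.
\end{proof}

\noindent\emph{Remark.} Thinness is what lets us use Lemma \ref{glue}(2). If $A^\Gamma$ contained a compact surface of positive self-intersection, then any closed manifold $R$ containing a neighborhood of that surface would have $b_2^+>0$. The corresponding degree would vanish and the count would give no bound.

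\medskip
The last step used only that $f$ is an embedding which is onto on $\pi_1$.

\begin{scholium}
For $i'>i$, no embedding $A_{n_{i'}}\hookrightarrow A_{n_i}$ is surjective on fundamental groups, although the two manifolds are homeomorphic relative to the boundary.\qed
\end{scholium}

\section{Relation to Heegaard embeddings and slice disks}

Suppose the height function on $M\subset\R^4$ is Morse with a single local maximum. Agol and Freedman \cite{AF} prove that such an embedding is isotopic to a Heegaard embedding, whose generic level sets are Heegaard surfaces of the level $3$-spheres. A critical point of index $i$ adds an $i$-handle to one side or the other, and in $S^4$ the top critical point can be assigned to either side \cite[\S2]{AF}. So both sides have handle decompositions with handles of index at most $2$. The next theorem contains part (4) of Corollary \ref{cor}.

\begin{theorem}
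Suppose $M$ has a Heegaard embedding with a side that is aspherical and not contractible. Then $M$ satisfies the conclusion of Theorem \ref{main}. Moreover, every finite connected $2$-complex is homotopy equivalent to a side of some Heegaard embedding.
\end{theorem}

\begin{proof}
Let $A$ be the side in question. Its fundamental group is nontrivial, and it is torsion-free since $A$ is a finite-dimensional aspherical complex. A compact subset of the universal cover $\widetilde A$ lies in a finite connected subhandlebody $V$. There are no $3$-handles, so $H_3(V)=0$ and $H_2(V)$ injects into $H_2(\widetilde A)=0$. By Lemma \ref{double}, $A$ is thin.

For the second statement, take a presentation whose complex has the required homotopy type. Let $N\subset\R^3$ be a thickened planar surface with one hole for each generator. Represent the relators by a link $\Lambda\subset\inter N$. Crossing changes in the planar diagram are homotopies in $N$, so we may assume that $\Lambda$ is an unlink in $\R^3$. Let $A$ be the union of $N\times[0,1]$ with neighborhoods of standard disks for $\Lambda$ in $\R^3\times(-\infty,0]$. It has the required homotopy type.

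We can build $N$ from a tubular neighborhood of $\Lambda$ without $3$-handles, and we can reduce $N$ to a single ball by cutting along disks. Tilt the horizontal parts of $\partial A$ at levels $0$ and $1$ according to these two decompositions. The height function then has a single local maximum, and the theorem of Agol and Freedman applies.
\end{proof}

If the $2$-complex is acyclic, then $M$ is a homology sphere. The presentation complex of Higman's four-generator group is acyclic and aspherical, so it gives a further homology sphere covered by Theorem \ref{main}.

The side $B$ played no part in distinguishing the $A_n$, and the same argument applies in the $4$-ball.

\begin{scholium}
Every nonempty slice link bounds infinitely many systems of slice disks in $B^4$ that are topologically isotopic relative to the boundary and have pairwise non-diffeomorphic complements.
\end{scholium}

\begin{proof}
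Let $A$ be the exterior of one system of disks. It is thin by Proposition \ref{bone}. Circles in $B^4$ are unknotted, so the insertions that produce $A_n$ leave $B^4$ unchanged relative to its boundary. The homeomorphisms $A_n\to A_0$ extend to homeomorphisms of $B^4$ that fix the boundary, and these are isotopic to the identity by the Alexander trick. The exteriors $A_{n_i}$ are distinguished as in Section 4.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} I.~Agol and M.~Freedman, \emph{Simplifying $3$-manifolds in $\R^4$}, arXiv:1306.2391.

\bibitem{BF} S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem{BN} H.~Boden and M.~Nagel, \emph{Concordance group of virtual knots}, Proc. Amer. Math. Soc. \textbf{145} (2017), 5451--5461.

\bibitem{CS} S.~Cappell and J.~Shaneson, \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. \textbf{99} (1974), 277--348.

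\bibitem{Fillings} \emph{Contractible fillings, exotic embeddings of homology three-spheres, and braided surface bundles}, arXiv:2612.17198.

\bibitem{Fintushel} R.~Fintushel, \emph{Locally smooth circle actions on homotopy $4$-spheres}, Duke Math. J. \textbf{43} (1976), 63--70.

\bibitem{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{Froyshov} K.~Fr{\o}yshov, \emph{Compactness and gluing theory for monopoles}, Geom. Topol. Monogr. \textbf{15}, 2008.

\bibitem{HT} I.~Hambleton and L.~Taylor, \emph{A guide to the calculation of the surgery obstruction groups for finite groups}, Surveys on surgery theory, Vol.~1, Ann. of Math. Stud. \textbf{145}, 2000, 225--274.

\bibitem{Hillman} J.~Hillman, \emph{Locally flat embeddings of $3$-manifolds in $S^4$}, arXiv:2408.10535.

\bibitem{Kervaire} M.~Kervaire, \emph{Les n{\oe}uds de dimensions sup\'erieures}, Bull. Soc. Math. France \textbf{93} (1965), 225--271.

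\bibitem{KMT} H.~Konno, A.~Mukherjee and M.~Taniguchi, \emph{Exotic codimension-$1$ submanifolds in $4$-manifolds and stabilizations}, arXiv:2210.05029.

\bibitem{Litherland} R.~Litherland, \emph{Deforming twist-spun knots}, Trans. Amer. Math. Soc. \textbf{250} (1979), 311--331.

\bibitem{Lueck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{McCullough} D.~McCullough, \emph{Isometries of elliptic $3$-manifolds}, J. London Math. Soc. \textbf{65} (2002), 167--182.

\bibitem{Miyazawa} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in $4$-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem{Nakamura} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole invariants}, J. Differential Geom. \textbf{101} (2015), 507--549.

\bibitem{Niu} W.~Niu, \emph{Exotic Brunnian links in the $4$-sphere}, arXiv:2612.24128.

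\bibitem{Pao} P.~S.~Pao, \emph{Nonlinear circle actions on the $4$-sphere and twisting spun knots}, Topology \textbf{17} (1978), 291--296.

\bibitem{Plotnick} S.~Plotnick, \emph{Fibered knots in $S^4$: twisting, spinning, rolling, surgery, and branching}, Contemp. Math. \textbf{35} (1984), 437--459.

\bibitem{Verjovsky} A.~Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

\bibitem{Zeeman} E.~C.~Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965), 471--495.

\end{thebibliography}
\end{document}
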